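\documentclass{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[parfill]{parskip}
\usepackage{hyperref}
\numberwithin{equation}{subsection}
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{Proposition}[subsection]{Proposition}
\newtheorem*{TheoremX}{Theorem \ref{T.main}}
\newtheorem*{TheoremY}{Theorem \ref{T.formal}}
\newlist{steps}{enumerate}{1}
\setlist[steps]{wide=15pt,label=(\roman*)}
\newcommand{\BT}{\mathcal{BT}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fM}{\mathfrak{M}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}

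\title{Non-archimedean uniformization along buildings of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split simply connected simple group of rank $r$ over a $p$-adic field $K$, with Bruhat-Tits building $\BT$, and let $\Gamma\subset G(K)$ be a torsion-free cocompact lattice. In type $A$, the complex $\Gamma\backslash\BT$ is a skeleton of a smooth projective variety, namely of a quotient of Drinfeld's space. We show that in all the other types, the exceptional ones included, it is a skeleton of a smooth projective variety of dimension $r$ over a local field of characteristic $p$. The variety is obtained from a smooth formal scheme with an action of $G(K)$, which we construct by thickening a union of Deligne-Lusztig varieties.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $K$ be a finite extension of $\mathbb{Q}_p$ with residue field $\FF=\FF_q$. Drinfeld's space $\Omega\subset\mathbb{P}^r_K$ \cite{Dr} comes with a building map $\lambda$ to the Bruhat-Tits building $\BT$ of $\mathrm{SL}(r+1,K)$, and much of its function theory can be read off from $\BT$. This holds for its cohomology, by Schneider and Stuhler \cite{SS}, and for its invertible functions, by Gekeler \cite{Ge}. A main reason for the interest in $\Omega$ is the uniformization theorem of Mumford \cite{Mu72}, Mustafin \cite{Mus} and Kurihara \cite{Ku}. For each torsion-free cocompact lattice $\Gamma$, the quotient $\Gamma\backslash\Omega$ is a smooth projective variety, and $\lambda$ induces a deformation retraction
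\begin{equation}\label{E.classical}
\Gamma\backslash\Omega\longrightarrow\Gamma\backslash\BT \tag{0.1}
\end{equation}
of its Berkovich space. We express the latter by calling $\Gamma\backslash\BT$ a \textbf{skeleton} of the variety.

Now replace $\mathrm{SL}(r+1)$ with a split simply connected simple group $G$ of rank $r$ and of \textbf{type different from $\boldsymbol{A}$}. The building is still there, and so are the cocompact lattices \cite{BH}, but the varieties have been missing. Analogues of $\Omega$ inside flag varieties were studied by van der Put and Voskuil \cite{PV} and, as period domains, by Rapoport and Zink \cite{RZ}; see \cite{SZ} for their relation to buildings. Their quotients are not proper in general, as Voskuil \cite{Vo} shows for a unitary group in three variables. The uniformizations in use, up to the recent \cite{MV}, rest on products of Drinfeld spaces. To our knowledge, no smooth projective variety was known whose skeleton is a quotient of an irreducible Bruhat-Tits building of type other than $\tilde A$.

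This paper constructs such varieties for all types and all $\Gamma$. Although the group is $p$-adic, they live in characteristic $p$. Let $k$ be an algebraic closure of $\FF$ and $C$ the completed algebraic closure of $k((t))$.

\begin{TheoremX}
Let $\Gamma\subset G(K)$ be a torsion-free cocompact lattice. There is a smooth projective variety $X$ of dimension $r$ over $\FF'(t)$, for some finite extension $\FF'$ of $\FF$, such that $\Gamma\backslash\BT$ is a strong deformation retract of $X_C^{\mathrm{an}}$. Thus
\[
X_C^{\mathrm{an}}=\Gamma\backslash Y
\]
for a smooth contractible analytic space $Y$ with a $\Gamma$-equivariant building map $\lambda\colon Y\to\BT$.
\end{TheoremX}

There is no restriction on $p$ or on $K$. For instance, each torsion-free cocompact lattice in $E_8(\mathbb{Q}_2)$ is the fundamental group of an aspherical smooth projective Berkovich space of dimension $8$.

The variety $X$ depends on choices, but it comes from an object that carries an action of the whole group and takes the place of the semistable formal model of $\Omega$.

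\begin{TheoremY}
There is a smooth formal $k$-scheme $\cY$ of dimension $r+1$ with an action of $G(K)$ such that:
\begin{enumerate}[label=$\mathrm{(\alph*)}$]
\item the reduced scheme $Z$ of $\cY$ is a divisor with strict normal crossings, whose dual complex is equivariantly isomorphic with $\BT$;
\item the closed strata of $Z$ are projective Deligne-Lusztig varieties of Coxeter type;
\item some $G(K)$-invariant effective divisor with support $Z$ is ample on each component of $Z$.
\end{enumerate}
\end{TheoremY}

Property (c) allows us to embed $\Gamma\backslash Z$ as an ample divisor in a projective variety (Theorem \ref{T.alg}), and $X$ is the generic member of a pencil through this divisor.

Several ideas in the proof come from elsewhere. Unions of Coxeter varieties indexed by a building occur as basic loci of Shimura varieties \cite{GH}, and $\cY$ is modelled on the special fiber of a Rapoport-Zink space \cite{RZ}. We thicken $Z$ by a fixed point argument with Witt vectors, as in the theory of displays of Zink \cite{Zi} and B\"ultel-Pappas \cite{BP}. That deformation theory in characteristic $p$ can reach groups without Shimura varieties was shown by B\"ultel \cite{Bu}, who constructed abelian varieties with given monodromy.

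The displays of \cite{BP} require a minuscule coweight, which $G_2$, $F_4$ and $E_8$ do not have. We use instead a Coxeter element of the affine Weyl group. The essential observation, Lemma \ref{L.cong}, is that this element is still short enough for a single division by a uniformizer to suffice. The positivity in (c) comes down to the inequality $q+1>2\sqrt q$.

The analogy with \eqref{E.classical} has limits. The space $Y$ is not Stein, and we obtain no varieties in characteristic zero. This is discussed in Section 5.

\section{Background}

\subsection{} We keep $K$, $\FF$, $k$ and $C$ as above, and let $O$ be the ring of integers of $K$ and $\pi$ a uniformizer. A formal $k$-scheme is called \textbf{smooth} if it is locally noetherian and regular and its reduced scheme is locally of finite type. A map of affine schemes is \textbf{pro-\'etale} if it is a filtered projective limit of \'etale maps. Such maps are flat and formally \'etale.

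\subsection{} Throughout, $G$ is a split, simply connected, almost simple $K$-group of rank $r$, not of type $A$. So $r\ge2$. Fix a split maximal torus and a Chevalley system $(x_\alpha)$. For an affine root $\psi=\alpha+n$ put $x_\psi(u)=x_\alpha(\pi^nu)$. Let $\alpha_i$, $i\in S=\{0,\dots,r\}$, be the simple affine roots. They satisfy $\sum n_i\alpha_i=1$ with positive integers $n_i$. We also write $\alpha_i$ for the linear part and $\alpha_i^\vee$ for its coroot, so that
\begin{equation}\label{E.null}
\sum_{i\ne j}n_i\langle\alpha_i,\alpha_j^\vee\rangle=-2n_j .
\end{equation}
The affine Dynkin diagram is a tree with at least three nodes. We may therefore fix a partition
\begin{equation}\label{E.col}
S=S'\sqcup S'',\qquad \#S''\ge2,
\end{equation}
such that each edge joins $S'$ with $S''$.

The letter $J$ always denotes a proper subset of $S$. It determines the facet $\sigma_J$ of $\BT$ on which $\alpha_j=0$ for $j\in J$ and $\alpha_i>0$ for $i\notin J$. The vertices of $\sigma_J$ have the \textbf{types} $i\notin J$, and $G(K)$ preserves types. Let $P_J\subset G(K)$ be the stabilizer of $\sigma_J$.

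\subsection{} We use the following from Bruhat-Tits theory \cite{BT}. There is a smooth affine $O$-model $\cP_J$ of $G$ with connected fibers and $\cP_J(O)=P_J$. The reductive quotient $\bar G_J$ of its special fiber has a split maximal torus $\bar T$ independent of $J$, and simple roots $\alpha_j$ ($j\in J$). Let $\bar B_J$ be the corresponding Borel subgroup and $\bar U_J^-$ the opposite maximal unipotent subgroup. If $\psi\ge0$ on $\sigma_J$, then $x_\psi$ extends to $\mathbb{G}_a\to\cP_J$. Its image in $\bar G_J$ is trivial if $\psi>0$ on $\sigma_J$, and is a root group otherwise.

The Iwahori model $\cI=\cP_\emptyset$ is the dilatation of $\cP_J$ along the pre-image of $\bar B_J$. That is, for each flat $O$-algebra $A$,
\begin{equation}\label{E.dil}
\cI(A)=\{g\in\cP_J(A)\mid\text{the image of $g$ in $\bar G_J(A/\pi)$ lies in $\bar B_J(A/\pi)$}\}.
\end{equation}
We write $\tau(h)$ for the image of a point $h$ of $\cI$ in $\bar G_\emptyset=\bar T$.

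\subsection{} For an $\FF$-algebra $R$ let $W(R)$ be the ring of ramified Witt vectors relative to $O$, with Frobenius $F$, Verschiebung $V$ and Teichm\"uller map $[\,\cdot\,]$. Here $F$ is induced by $x\mapsto x^q$, we have $FV=VF=\pi$, and $W(R)/VW(R)=R$. The kernel of $W(R)/\pi\to R$ has square zero. If $R$ is reduced, $W(R)$ is flat over $O$. If $R$ is a perfect field, $A=W(R)$ is a discrete valuation ring, and
\begin{equation}\label{E.cap}
\cP_{S'}(A)\cap\cP_{S''}(A)=\cI(A).
\end{equation}

The functors $\mathbf P_J(R)=\cP_J(W(R))$ and $\mathbf I=\mathbf P_\emptyset$ are affine group schemes over $\FF$ with Frobenius endomorphism $F$. They are projective limits of smooth connected algebraic groups with smooth surjective transition maps, hence geometrically integral and formally smooth. For $g\in\mathbf P_J(R)$ let $\bar g$ be its image in $\bar G_J(R)$. Since $FV=\pi$, the map $F\colon W(R)\to W(R)/\pi$ factors through $R$. So \eqref{E.dil} gives, for reduced $R$:
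\begin{equation}\label{E.frob}
g\in\mathbf P_J(R)\ \text{ and }\ \bar g\in\bar B_J(R)\quad\Longrightarrow\quad F(g)\in\mathbf I(R).
\end{equation}

\subsection{} For $u=(u_i)_{i\in S}$ define
\[
b'(u)=\prod_{i\in S'}x_{-\alpha_i}(u_i),\qquad b''(u)=\prod_{j\in S''}x_{-\alpha_j}(u_j),\qquad b(u)=b'(u)\,b''(u).
\]
Root groups of non-adjacent nodes commute, so $b'$ and $b''$ are additive in $u$. We regard $\Af^J$ as the subspace of $\Af^S$ on which the coordinates outside $J$ vanish. Then $b$ maps $\Af^J$ to $\cP_J$, and reduces to a closed immersion $\bar b\colon\Af^J\to\bar U_J^-$.

\subsection{}\label{S.DL} Let $c_J$ be the Coxeter element of $\bar G_J$ in which the reflections from $S'$ precede those from $S''$. The \textbf{Coxeter variety} $Z_J\subset\bar G_J/\bar B_J$ consists of the $g\bar B_J$ with $g^{-1}F(g)$ in the closure of $\bar B_Jc_J\bar B_J$. We need three facts from \cite[Lemma 9.11]{DL} and \cite[Sections 1, 2 and 4]{Lu}.
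\begin{enumerate}[label=(\alph*)]
\item $Z_J$ is smooth, projective and geometrically irreducible of dimension $\#J$.
\item For $J_1\subset J$, the locus where $g^{-1}F(g)$ lies in the closure of $\bar B_Jc_{J_1}\bar B_J$ is the disjoint union of the $\gamma Z_{J_1}$, $\gamma\in P_J/P_{J_1}$.
\item Each point with $g^{-1}F(g)\in\bar B_Jc_J\bar B_J$ has the form $u\bar B_J$, where $u\in\bar U_J^-$ and $u^{-1}F(u)\in\bar b(\Af^J)$.
\end{enumerate}

\section{Moving Iwahori elements past the Coxeter product}

The next lemma is the only place where we use $\#S''\ge2$.

\begin{Lemma}\label{L.cong}
Let $A$ be a flat $O$-algebra and $u,v\in A^S$. If $u\equiv v\pmod\pi$, then $b(u)b(v)^{-1}$ lies in $\cI(A)$ and has trivial image in $\bar T(A/\pi)$. Conversely, if $A=W(E)$ for a perfect field $E$ and $b(u)b(v)^{-1}\in\cI(A)$, then $u\equiv v\pmod\pi$.
\end{Lemma}

\begin{proof}
We have
\begin{equation}\label{E.diff}
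b(u)b(v)^{-1}=b'(u-v)\cdot b'(v)\,b''(u-v)\,b'(v)^{-1}.
\end{equation}
Let $N$ be the kernel of $\cP_{S'}(A)\to\bar G_{S'}(A/\pi)$. It is normalized by $b'(v)$, lies in $\cI(A)$, and is killed by $\tau$. Suppose $u\equiv v$. Then $b'(u-v)\in N$, and $b''(u-v)$ is a product of elements of the groups $x_{1-\alpha_j}(A)$ with $j\in S''$. On $\sigma_{S'}$ we have $\sum_{j\in S''}n_j\alpha_j=1$, a sum of at least two positive terms. Hence $1-\alpha_j>0$ there, and $b''(u-v)\in N$. This gives the first assertion.

For the converse, \eqref{E.diff} shows that $b''(u-v)\in\cP_{S'}(A)$. By \eqref{E.cap} it lies in $\cI(A)$, so $u_j\equiv v_j$ for $j\in S''$. Then $b''(u-v)\in N$ as before. Therefore $b'(u-v)\in\cI(A)$, and $u_i\equiv v_i$ for $i\in S'$.
\end{proof}

\subsection{}\label{S.proc} Let $A$ be a flat $O$-algebra, $u\in A^S$ and $h\in\cI(A)$. We try to move $h$ to the left of $b(u)$ in two steps.

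Suppose that the image of $b''(u)h$ in $\bar G_{S''}(A/\pi)$ lies in the open cell $\bar B_{S''}\bar U_{S''}^-$. Lift its second component to some $b''(v)$. Then $h_1=b''(u)\,h\,b''(v)^{-1}$ belongs to $\cI(A)$ by \eqref{E.dil}. Suppose next that the image of $b'(u)h_1$ lies in the open cell of $\bar G_{S'}$, and choose the remaining coordinates of $v$ in the same way. The result is
\begin{equation}\label{E.move}
b(u)\,h=h_2\,b(v)\qquad\text{with }h_2\in\cI(A),\ v\in A^S.
\end{equation}

If $A=W(E)$ with $E$ a perfect field and $b(u)h\in\cI(A)b(w)$ for some $w\in A^S$, then both steps succeed, whatever the lifts. Indeed, $b''(u)\,h\,b''(w)^{-1}$ lies in $\cI(A)$ by \eqref{E.cap}. So the first step succeeds, with $v_j\equiv w_j$ for $j\in S''$. By Lemma \ref{L.cong} we may assume $v_j=w_j$, and then $b'(u)h_1\in\cI(A)b'(w)$.

The groups $\bar G_{S'}$ and $\bar G_{S''}$ are of type $A_1\times\dots\times A_1$. Modulo $\pi$, each step thus consists in moving a torus element past the root groups and applying the identity
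\[
\begin{pmatrix}1&0\\x&1\end{pmatrix}\begin{pmatrix}1&y\\0&1\end{pmatrix}
=\begin{pmatrix}e&y\\0&e^{-1}\end{pmatrix}\begin{pmatrix}1&0\\ex&1\end{pmatrix},\qquad e=(1+xy)^{-1}.
\]
We find units $e_i\equiv1\pmod{u_i}$ of $A/\pi$ such that $\tau(h_2)=\tau(h)\prod_{i\in S}\alpha_i^\vee(e_i)$ and $v_i\equiv\varepsilon_iu_i\pmod\pi$, where
\begin{equation}\label{E.eps}
\varepsilon_i=\begin{cases}e_i\,\alpha_i(\tau(h)),&i\in S'',\\[2pt]
e_i\,\alpha_i\bigl(\tau(h)\prod_{j\in S''}\alpha_j^\vee(e_j)\bigr),&i\in S'.\end{cases}
\end{equation}

Now let $A=W(R)$ and $u=[a]$ with $a\in R^S$. The coordinates of $v$ need not be congruent to Teichm\"uller lifts modulo $\pi$, but those of $F(v)$ are. We therefore put
\[
\beta(a)=F(b([a]))=b([a^q]).
\]

\begin{Proposition}\label{P.act}
There are an open subscheme $\cU\subset\Af^S\times\mathbf I$ and morphisms $(a,h)\mapsto a*h\in\Af^S$ and $(a,h)\mapsto\kappa(a,h)\in\mathbf I$ on $\cU$ with the following properties.
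\begin{enumerate}[label=$\mathrm{(\roman*)}$]
\item For reduced $R$, $a,a'\in R^S$ and $h,h'\in\mathbf I(R)$, the equation
\begin{equation}\label{E.act}
\beta(a)F(h)=h'\beta(a')
\end{equation}
holds if and only if $(a,h)\in\cU(R)$, $a'=a*h$ and $h'=\kappa(a,h)$.
\item We have $a*1=a$ and $\kappa(a,1)=1$. For any $R$, if $(a,h_1)$ and $(a*h_1,h_2)$ lie in $\cU(R)$, then so does $(a,h_1h_2)$, and
\[
a*(h_1h_2)=(a*h_1)*h_2,\qquad\kappa(a,h_1h_2)=\kappa(a,h_1)\,\kappa(a*h_1,h_2).
\]
\item There are units $e_i\equiv1\pmod{a_i}$ on $\cU$ such that, with $\varepsilon_i$ as in \eqref{E.eps},
\[
(a*h)_i=\varepsilon_ia_i,\qquad\tau(\kappa(a,h))=\Bigl(\tau(h)\prod_{i\in S}\alpha_i^\vee(e_i)\Bigr)^q .
\]
\end{enumerate}
\end{Proposition}

\begin{proof}
Over a reduced ring, $(a,h)$ determines $(a',h')$ in \eqref{E.act}. To see this, apply the converse part of Lemma \ref{L.cong} over the perfect closures of the residue fields.

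Let $\cU$ be the set of points $(a,h)$ for which $b([a])h\in\cI(W(E))\,b(W(E)^S)$, where $E$ is the perfect closure of the residue field. The schemes $\Spec W(R)/\pi$ and $\Spec R$ have the same points, and the two conditions in \ref{S.proc} are open. Hence each point of $\cU$ has an affine open neighborhood $\Spec R$ in $\Af^S\times\mathbf I$ over which \eqref{E.move} holds, with $A=W(R)$ and $u=[a]$. In particular, $\cU$ is open. Write $v=[a']+V(w)$, so that $F(v)=[a'^q]+\pi w$. Applying $F$ to \eqref{E.move}, we get \eqref{E.act} with
\[
h'=F(h_2)\cdot b(F(v))\,\beta(a')^{-1},
\]
and $h'\in\mathbf I(R)$ by Lemma \ref{L.cong}. By uniqueness, these local solutions glue to morphisms on $\cU$. Conversely, if \eqref{E.act} holds, then applying $F^{-1}$ at each point shows that $(a,h)\in\cU(R)$. This proves (i).

Assertion (ii) follows from (i), because the scheme of all such triples $(a,h_1,h_2)$ is reduced. The formulas in (iii) hold locally by \ref{S.proc} and Lemma \ref{L.cong}. They determine the $\varepsilon_i$ and the $e_i$, since $\cU$ is integral, and so hold globally.
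\end{proof}

The equation $\kappa(a,h)=h$ says that $\beta(a*h)=h^{-1}\beta(a)F(h)$. The following result, on which the construction of $\cY$ rests, states that its solutions deform uniquely along the coordinate hyperplanes of $\Af^S$.

\begin{Proposition}\label{P.lift}
Let $R$ be an $\FF$-algebra with a nilpotent ideal $\fa$, and let $a\in R^S$ satisfy $a_i\in\fa$ for $i\notin J$. Each solution $h_0\in\mathbf I(R/\fa)$ of $\kappa(a,h_0)=h_0$ has a unique lift $h\in\mathbf I(R)$ with $\kappa(a,h)=h$.
\end{Proposition}

\begin{proof}
\begin{steps}
\item Put $\kappa_2(a,h)=\kappa(a,\kappa(a,h))$, which is defined on an open subscheme of $\cU$. We claim that its differential with respect to $h$ vanishes over $\Af^J$.

It suffices to check this at the generic point. Let $E_0$ be the perfect closure of the function field of $\Af^J$, let $E$ be the function field of $\mathbf I_{E_0}$, and let $(a,h)$ be the tautological point. We will show that $\kappa_2(a,h)\in\mathbf I(E^q)$, which implies the claim.

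Put $h'=\kappa(a,h)$, $a'=a*h$ and $a''=a*h'$. Both $a'$ and $a''$ lie in $\Af^J$, by \ref{P.act}(iii). Equation \eqref{E.act} gives
\[
h'=F\bigl(b([a])\,h\,b([a'])^{-1}\bigr)\in\mathbf P_J(E^q).
\]
In the same way, $\kappa_2(a,h)=F(g)$ with $g=b([a])\,h'\,b([a''])^{-1}\in\mathbf P_J(E)$. As $F(g)\in\mathbf I(E)$, we have $\bar g\in\bar B_J(E)$. Thus
\[
\bar b(a)\,\bar h'=\bar g\cdot\bar b(a'')
\]
is the decomposition in the open cell $\bar B_J\bar U_J^-$ of a point which is rational over $E^q\supset E_0$. So $a''$ is rational over $E^q$, and $g\in\mathbf P_J(E^q)$. Now \eqref{E.frob}, applied to the field $E^q$, yields $F(g)\in\mathbf I(E^q)$.

\item The set of lifts of $h_0$ to $\mathbf I(R)$ is non-empty, and $\phi(h)=\kappa(a,h)$ maps it to itself. Let two lifts $h,\tilde h$ be congruent modulo $\fa^n$, $n\ge1$. Modulo $\fa^{n+1}$ they differ by a derivation at $h_0$ with values in $\fa^n/\fa^{n+1}$. Since $a\bmod\fa$ is a point of $\Af^J$, step (i) shows that $\phi^2(h)\equiv\phi^2(\tilde h)\pmod{\fa^{n+1}}$. Hence a high iterate of $\phi$ is constant, and its value is the only fixed point of $\phi$. \qedhere
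\end{steps}
\end{proof}

\section{The formal scheme $\cY$}

\subsection{} From now on all schemes are taken over $k$. Put
\[
\tilde Z_J=\{(a,g)\in\Af^J\times\mathbf P_J\mid g^{-1}F(g)=b([a])\}.
\]
By Lang's theorem this affine scheme is a profinite \'etale Galois covering of $\Af^J$, whose group $P_J$ acts on $g$ from the left. There is a $P_J$-equivariant affine morphism
\[
\rho\colon\tilde Z_J\longrightarrow Z_J,\qquad(a,g)\longmapsto\bar g\bar B_J .
\]

\begin{Lemma}\label{L.cover}
The map $\rho$ is surjective, and pro-\'etale over each affine open subset of $Z_J$. For $J_1\subset J$, the pre-image of $\bigsqcup\gamma Z_{J_1}$ is the locus $a\in\Af^{J_1}$.
\end{Lemma}

\begin{proof}
If the non-zero coordinates of $a$ are those in $J_1$, then $\bar b(a)\in\bar B_Jc_{J_1}\bar B_J$. Together with \ref{S.DL}(b) this gives the second assertion.

The map $\rho$ factors through the finite subcovering $\{\bar g\in\bar G_J\mid\bar g^{-1}F(\bar g)\in\bar b(\Af^J)\}$. By Lang's theorem for $\bar U_J^-$, the latter is a disjoint union of $\bar G_J(\FF)$-translates of its intersection with $\bar U_J^-$. This intersection is smooth of dimension $\#J$ and embeds in the flag variety, so it is open in $Z_J$. Hence $\rho$ is pro-\'etale. It is surjective by \ref{S.DL}(b) and (c), applied to all subsets of $J$.
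\end{proof}

\subsection{}\label{S.datum} Let $\hat\Af$ be the completion of $\Af^S$ along $\Af^J$, with ideal of definition $\fa=(a_i\mid i\notin J)$. Each pro-\'etale map $U\to\Af^J$ has the \textbf{thickening} $U\times\Spf k[[a_i\mid i\notin J]]$, which is formally \'etale over $\hat\Af$. We are going to descend the thickening of $\tilde Z_J$ along $\rho$.

The scheme $\tilde Z_J\times_{Z_J}\tilde Z_J$ is affine and reduced. It carries two tautological points $(a,g)$ and $(a',g')$ of $\tilde Z_J$, and it has two thickenings, one through $a$ and one through $a'$. As $\bar g^{-1}\bar g'\in\bar B_J$, \eqref{E.frob} shows that
\begin{equation}\label{E.h0}
h_0=F(g^{-1}g')
\end{equation}
is a point of $\mathbf I$. Applying $F$ to the identity $b([a])F(g^{-1}g')=g^{-1}g'\,b([a'])$, we get $\beta(a)F(h_0)=h_0\beta(a')$. That is,
\[
\kappa(a,h_0)=h_0,\qquad a*h_0=a'.
\]
By Proposition \ref{P.lift}, $h_0$ extends uniquely to a solution $h$ of $\kappa(a,h)=h$ on the first thickening. Then $a*h$ is a map to $\hat\Af$ which extends $a'$. By formal \'etaleness it determines a map $\theta$ from the first thickening to the second one, which is the identity on the reduced scheme.

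This $\theta$ is a descent datum. On the triple fiber product, let $h_{12},h_{23},h_{13}$ be the three pull-backs of $h$, all regarded on the first thickening. By \ref{P.act}(ii), the product $h_{12}h_{23}$ is a fixed point of $\kappa(a,\cdot)$, and it has the same reduction as $h_{13}$. Hence $h_{12}h_{23}=h_{13}$ by uniqueness. It follows that $(a*h_{12})*h_{23}=a*h_{13}$, which is the cocycle condition. Similarly, $\theta$ is the identity on the diagonal, so it is an isomorphism. By \ref{P.act}(iii), it preserves each of the ideals $(a_i)$.

\begin{Proposition}\label{P.local}
For each $J$ there is a smooth formal scheme $\cY_J$ of dimension $r+1$ with reduced scheme $Z_J$, with an action of $P_J$, and with $P_J$-stable smooth divisors $D_i$ $(i\in S)$ that cross normally. For $J_1\subset J$ we have
\[
\bigcap_{i\notin J_1}D_i=\bigsqcup_{\gamma\in P_J/P_{J_1}}\gamma Z_{J_1},
\]
and the completion of $\cY_J$ along $Z_{J_1}$ is identified with $\cY_{J_1}$. These identifications are transitive and respect the divisors and the actions of $P_{J_1}$.
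\end{Proposition}

\begin{proof}
\begin{steps}
\item Let $\Spec B_1\subset Z_J$ be an affine open subset and $R_1^\bullet$ the Amitsur complex of the faithfully flat map $\rho$ over it. By \ref{S.datum}, the thickenings modulo $\fa^n$ form a cosimplicial ring $R_n^\bullet$. The graded pieces of its $\fa$-adic filtration are the Amitsur complexes of modules with descent data, namely of the symmetric powers of the free module $\fa/\fa^2$. By faithfully flat descent they have no higher cohomology. Their $H^0$ are the modules $\Sym^mN$ for a projective $B_1$-module $N$ of rank $r+1-\#J$.

So $B=\varprojlim_nH^0(R_n^\bullet)$ is a complete filtered ring with graded ring $\Sym_{B_1}N$. It is therefore a regular noetherian adic ring of dimension $r+1$. The construction commutes with localization, as one checks on graded rings, and the $\Spf B$ glue to a smooth formal scheme $\cY_J$. The map from the thickening of $\tilde Z_J$ to $\cY_J$ is an isomorphism on completed local rings at $k$-points, again because this holds on graded rings.

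\item The same argument applies modulo $a_i$. It yields the divisor $D_i$, whose pull-back is given by $a_i=0$. Thus the $D_i$ are smooth and cross normally, and Lemma \ref{L.cover} describes their intersections. The element \eqref{E.h0} is unchanged if $(g,g')$ is replaced with $(\gamma g,\gamma g')$, $\gamma\in P_J$. So the action of $P_J$ descends.

\item For $J_1\subset J$, the natural map $\tilde Z_{J_1}\to\tilde Z_J$ extends uniquely to a map of the thickenings over $\Af^S$. It is compatible with \eqref{E.h0}, and hence with $h$ and $\theta$ by the uniqueness in Proposition \ref{P.lift}. We obtain a $P_{J_1}$-equivariant map $\cY_{J_1}\to\cY_J$, transitive in $J$. It induces the inclusion $Z_{J_1}\hookrightarrow Z_J$ and isomorphisms of completed local rings, and so identifies $\cY_{J_1}$ with the completion along $Z_{J_1}$. \qedhere
\end{steps}
\end{proof}

Next we determine the normal bundles. For a character $\chi$ of $\bar T$, let $\mathcal L(\chi)$ be the line bundle on $\bar G_J/\bar B_J$ whose sections satisfy $f(gx)=\chi(x)f(g)$ for $x\in\bar B_J$. It is ample if $\langle\chi,\alpha_j^\vee\rangle>0$ for all $j\in J$. Put
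\[
d_{ij}=\begin{cases}q+1,&i=j,\\ q\,\langle\alpha_i,\alpha_j^\vee\rangle,&i\ne j,\ i\in S'',\\ \langle\alpha_i,\alpha_j^\vee\rangle,&i\ne j,\ i\in S'.\end{cases}
\]

\begin{Proposition}\label{P.ample}
\begin{enumerate}[label=$\mathrm{(\roman*)}$]
\item In $\operatorname{Pic}(Z_J)\otimes\mathbb Q$, the restriction of $\cO(D_i)$ equals that of $\mathcal L(\chi_i)$, where $\chi_i$ is a rational character with $\langle\chi_i,\alpha_j^\vee\rangle=d_{ij}$ for $j\in J$.
\item There are pairwise distinct positive integers $l_i$ such that $\sum l_iD_i$ is ample on $Z_J$ for every $J$.
\end{enumerate}
\end{Proposition}

\begin{proof}
\begin{steps}
\item Both bundles are trivial on $\tilde Z_J$, and we compare their descent cocycles. Let $z\in\bar T$ be the torus component of $\bar g^{-1}\bar g'$. The cocycle of $\mathcal L(\chi)$ is $\chi(z)$, and that of $\cO(D_i)$ is $\varepsilon_i(a,h_0)$. We have $\tau(h_0)=z^q$ and $\kappa(a,h_0)=h_0$, and $e_i=1$ for $i\notin J$. As the base is reduced, \ref{P.act}(iii) gives
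\[
\prod_{j\in J}\alpha_j^\vee(e_j)=z^{1-q}.
\]
Choose rational characters $\varpi_j$ ($j\in J$) dual to the linearly independent $\alpha_j^\vee$ ($j\in J$), and put $\varpi_i=0$ for $i\notin J$. After raising to a power that clears denominators, $e_i=\varpi_i(z)^{1-q}$. By \eqref{E.eps}, $\varepsilon_i=\chi_i(z)$ in the same sense, where
\[
\chi_i=\begin{cases}q\alpha_i+(1-q)\varpi_i,&i\in S'',\\[2pt]
q\alpha_i+(1-q)\bigl(\varpi_i+\sum_{j\in S''}\langle\alpha_i,\alpha_j^\vee\rangle\varpi_j\bigr),&i\in S'.\end{cases}
\]
Pairing with $\alpha_j^\vee$ gives $d_{ij}$.

\item We need $\sum_il_id_{ij}>0$ for all $j\in S$. These inequalities define an open cone, so it suffices to find a positive real solution. Take $l_i=n_i$ for $i\in S''$ and $l_i=\sqrt q\,n_i$ for $i\in S'$. Then \eqref{E.null} gives, for $j$ in either class,
\[
\sum_il_id_{ij}=(q+1-2\sqrt q)\,l_j>0.\qedhere
\]
\end{steps}
\end{proof}

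\begin{Theorem}\label{T.formal}
There is a smooth formal $k$-scheme $\cY$ of dimension $r+1$ with an action of $G(K)$ such that:
\begin{enumerate}[label=$\mathrm{(\alph*)}$]
\item the reduced scheme $Z$ of $\cY$ is a divisor with strict normal crossings, whose dual complex is equivariantly isomorphic with $\BT$;
\item the closed strata of $Z$ are projective Deligne-Lusztig varieties of Coxeter type;
\item some $G(K)$-invariant effective divisor with support $Z$ is ample on each component of $Z$.
\end{enumerate}
\end{Theorem}

\begin{proof}
\begin{steps}
\item For a facet $\sigma=\gamma\sigma_J$ put $\cY_\sigma=\gamma P_J\times^{P_J}\cY_J$, and let $Z_\sigma$ be its reduced scheme. If $\sigma$ is a face of $\sigma'$, Proposition \ref{P.local} identifies $\cY_{\sigma'}$ with the completion of $\cY_\sigma$ along $Z_{\sigma'}$. The group $G(K)$ acts on this system.

For $n\ge1$ and $\emptyset\ne\Lambda\subset S$, let $Z_{\Lambda,n}$ be the disjoint union of the schemes $\bigcap_{i\in\Lambda}nD_i\subset\cY_\sigma$, where $\sigma$ runs through the facets whose set of vertex types is $\Lambda$. For $\Lambda\subset\Lambda'$, the scheme $Z_{\Lambda',n}$ is the closed subscheme of $Z_{\Lambda,n}$ cut out by the $nD_i$ with $i\in\Lambda'\setminus\Lambda$.

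\item We glue the $Z_{\{i\},n}$ along these subschemes. For $Q=k[[a_0,\dots,a_r]]$ and $\emptyset\ne\Sigma\subset S$, comparison of monomials shows that
\begin{equation}\label{E.glue}
Q\Big/\Bigl(\prod_{i\in\Sigma}a_i^n\Bigr)=\varprojlim_{\emptyset\ne\Lambda\subset\Sigma}Q/(a_i^n\mid i\in\Lambda).
\end{equation}
The same holds for $Q/(a_m^n)$ in place of $Q$ if $m\notin\Sigma$.

Suppose that the colimit of the $Z_{\Lambda,n}$ with $\Lambda\subset\{0,\dots,m-1\}$ exists as a scheme, with completed local rings as in \eqref{E.glue}. The subscheme $n(D_0+\dots+D_{m-1})$ of $Z_{\{m\},n}$ is the colimit of the corresponding $Z_{\Lambda\cup\{m\},n}$. So it maps to that scheme. The map is finite, injective, and surjective on completed local rings, hence a closed immersion. The push-out of two closed immersions of schemes locally of finite type over $k$ is again such a scheme, and its completed local rings are the fiber products \cite{Fe}. This gives the colimit for $\{0,\dots,m\}$.

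For $m=r$ we arrive at a scheme $Z(n)$. At a closed point of the open stratum of $Z_\sigma$, its completed local ring is that of the subscheme $n\sum D_i$ of $\cY_\sigma$.

\item It follows that $Z(n)$ is the closed subscheme of $Z(n+1)$ defined by the $n$-th power of the ideal of $Z=Z(1)$. Thus $\cY=\varinjlim Z(n)$ is a locally noetherian formal scheme with an action of $G(K)$, whose completion along $Z_\sigma$ is $\cY_\sigma$. In particular, it is smooth.

The components of $Z$ are the $Z_x$ for the vertices $x$ of $\BT$. Several of them meet exactly when the vertices span a facet $\sigma$, and then they meet transversally in the irreducible variety $Z_\sigma$. This proves (a) and (b). Write $D_i$ for the sum of the $Z_x$ with $x$ of type $i$, which agrees with the previous notation on each $\cY_\sigma$. Then (c) holds for
\[
H_0=\sum_{i\in S}l_iD_i
\]
by Proposition \ref{P.ample}. \qedhere
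\end{steps}
\end{proof}

\section{Projective quotients}

\subsection{} Let $\Gamma\subset G(K)$ be a torsion-free cocompact lattice. It acts freely on the set of facets, and $\Delta=\Gamma\backslash\BT$ is a finite connected complex. For a point of $Z$, the complement of the components that do not contain it is an open neighborhood. Since $\Gamma$ preserves types, this neighborhood is disjoint from all its non-trivial translates.

Hence $\fM=\Gamma\backslash\cY$ exists as a connected smooth formal scheme. Its reduced scheme $Z_\Gamma$ is a divisor with strict normal crossings and dual complex $\Delta$. We keep the names $D_i$ and $H_0$ for the divisors on $\fM$. The scheme $Z_\Gamma$ is a finite union of projective varieties on each of which $H_0$ is ample, so it is projective, with $H_0$ ample.

The next proof follows Grothendieck's method of algebraization \cite[Expos\'e XII]{SGA}. It is here that $r\ge2$ is needed.

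\begin{Theorem}\label{T.alg}
There is an integral projective $k$-variety $M$ of dimension $r+1$ which contains $Z_\Gamma$ in its smooth locus and whose completion along $Z_\Gamma$ is $\fM$. The divisor $H_0$ is ample on $M$.
\end{Theorem}

\begin{proof}
Let $L=\cO_{\fM}(H_0)$, with canonical section $s$. The scheme $H_0$ is projective and Cohen-Macaulay of pure dimension $r\ge2$, and $L$ is ample on it. By Serre's vanishing and duality theorems,
\[
H^1(H_0,L^n)=0\ \text{ for }|n|\gg0,\qquad H^0(H_0,L^n)=0\ \text{ for }n\ll0.
\]
The $s$-adic filtration of $L^n$ has the graded pieces $L^{n-m}|_{H_0}$, $m\ge0$. Therefore $H^0(\fM,L^n)$ and $H^1(\fM,L^n)$ are finite-dimensional for each $n$. The maps $s\colon H^1(\fM,L^{n-1})\to H^1(\fM,L^n)$ are surjective for $n\gg0$, and so they are bijective for $n\gg0$.

Put $B=\bigoplus_{n\ge0}H^0(\fM,L^n)$, an integral domain. By the above, for each $m\ge1$ the map
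\[
B/s^mB\longrightarrow\bigoplus_{n\ge0}H^0(mH_0,L^n)
\]
is bijective in large degrees. In particular $B/sB$, and hence $B$, is finitely generated. Let $M=\Proj B$. Its closed subschemes $\Proj(B/s^mB)$ are the schemes $mH_0$. Thus its completion along $Z_\Gamma$ is $\fM$, and $M$ is smooth of dimension $r+1$ there. For sufficiently divisible $m$, the divisor $mH_0$ is the zero scheme of the section $s^m$ of the ample bundle $\cO_M(m)$.
\end{proof}

\subsection{} Let $n$ be a large positive multiple of $p\prod_{i<j}(l_i-l_j)$, and put
\[
m_i=1+nl_i,\qquad H=\sum m_iD_i=Z_\Gamma+nH_0 .
\]
Then $H$ is very ample on $M$. The $m_i$ are prime to $p$. They are also \textbf{pairwise coprime}: a common prime factor of $m_i$ and $m_j$ would divide $n(l_i-l_j)$, hence $n$, which is impossible.

Let $f_0$ be the canonical section of $\cO_M(H)$. By Bertini's theorem there is a section $f_1$ whose zero set is transversal to all closed strata of $Z_\Gamma$; in particular, it misses those of dimension $0$. The data $M$, $f_0$, $f_1$ are defined over a finite field $\FF'$. We define $X$ as the hypersurface
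\begin{equation}\label{E.pencil}
f_0=t\,f_1
\end{equation}
in $M$ over $\FF'(t)$.

\begin{Theorem}\label{T.main}
The variety $X$ is smooth, projective and geometrically connected of dimension $r$, and $\Delta=\Gamma\backslash\BT$ is a strong deformation retract of $X_C^{\mathrm{an}}$. Thus $X_C^{\mathrm{an}}=\Gamma\backslash Y$ for a smooth contractible analytic space $Y$ with a $\Gamma$-equivariant building map $\lambda\colon Y\to\BT$.
\end{Theorem}

\begin{proof}
\begin{steps}
\item Let $\cX\subset M\times\Spec k[[t]]$ be given by \eqref{E.pencil}. Its special fiber is $H$. Consider a closed point of it in the open stratum of a cell $\sigma$ of $\Delta$, and let $\Lambda$ be the set of vertex types of $\sigma$. \'Etale locally, $\cX$ has the equation
\[
\text{(A)}\quad\prod_{i\in\Lambda}a_i^{m_i}=t\qquad\text{or}\qquad\text{(B)}\quad\prod_{i\in\Lambda}a_i^{m_i}=t\,w,
\]
according as $f_1$ is non-zero or zero at the point. Here the $a_i$ and $w$ are part of a coordinate system on $M$. In (A) we have absorbed a unit into one of the $a_i$, using $p\nmid m_i$.

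Both equations define normal toric varieties which are smooth where $t\ne0$, and smooth there over the $t$-line. As $\cX$ is proper, $X$ is smooth. Moreover $\cX$, with the boundary $\{tf_1=0\}$, is toroidal without self-intersection and log smooth over $k[[t]]$.

\item Let $\Pi$ be its polyhedral complex, that is, the part of its cone complex where $t$ has order $1$. The cells of $\Pi$ correspond to the strata in the special fiber. A cell $\sigma$ of $\Delta$ contributes one stratum of kind (A), with the simplex
\[
\Bigl\{v\in\mathbb R_{\ge0}^\Lambda\ \Big|\ \sum m_iv_i=1\Bigr\}.
\]
These simplices form a copy of $\Delta$. Each stratum of kind (B) over $\sigma$ contributes the polyhedron $\{v\in\mathbb R_{\ge0}^\Lambda\mid\sum m_iv_i\ge1\}$, whose bounded face is that simplex. Radial projection is compatible with passing to faces, and makes $\Delta$ a deformation retract of $\Pi$.

\item For $N\ge1$ let $\cX_N$ be the normalized base change of $\cX$ to $k[[t^{1/N}]]$. It is the base change in the category of fine saturated log schemes, and so is again log smooth. We claim that its polyhedral complex is still $\Pi$, with a rescaled integral structure.

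In case (B), and in case (A) with $\#\Lambda\ge2$, the monomial $t$ is a primitive vector of the character lattice; in the second case this holds because the $m_i$ are pairwise coprime. The base change of the local model is then a toric variety with the same cone. So each of these strata has exactly one stratum of $\cX_N$ above it.

There remain the components $Z_x$ of $Z_\Gamma$. Every component of the special fiber of $\cX_N$ above $Z_x$ maps onto $Z_x$. It therefore passes through the unique point above a given $0$-dimensional stratum of $Z_x$. By the toric description at that point, there is only one such component. This proves the claim.

\item Subdivide the cones of $\cX$ projectively into regular cones. This can be done without changing the cones on which $t$ has order zero, since they are already regular. The induced cells of $\Pi$ are products of a simplex and an orthant. Hence the union $\Pi_b$ of the bounded cells is a deformation retract of $\Pi$. It contains $\Delta$ as a subcomplex. By (ii) the inclusion $\Delta\subset\Pi_b$ is a homotopy equivalence, so $\Delta$ is a strong deformation retract of $\Pi_b$.

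By the theorem of Knudsen and Mumford \cite[Chapter III]{KKMS}, the compact complex $\Pi_b$ has a projective unimodular triangulation after rescaling by a suitable $N$. Taking products with the orthants extends it to $\Pi$. By (iii), this defines a toroidal modification $\cX'\to\cX_N$. It leaves the generic fiber unchanged and is strictly semistable over $k[[t^{1/N}]]$; compare \cite{Sa} for this construction in arbitrary residue characteristic. The dual complex of its special fiber is the triangulated $\Pi_b$.

\item By Berkovich's theorem \cite[Theorem 5.2]{Be}, the analytification over $C$ of the generic fiber of a proper strictly semistable scheme has a strong deformation retraction onto the dual complex of the special fiber. So $X_C^{\mathrm{an}}$ retracts onto $\Pi_b$, and then onto $\Delta$. In particular it is connected. Let $Y$ be the pull-back of the covering $\BT\to\Delta$ under this retraction, and $\lambda$ its projection to $\BT$. Then $Y$ is a smooth analytic space with $\Gamma\backslash Y=X_C^{\mathrm{an}}$, and $\lambda$ is a $\Gamma$-equivariant homotopy equivalence with the contractible complex $\BT$. \qedhere
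\end{steps}
\end{proof}

\section{Concluding remarks}

\subsection{} The numbers $d_{ij}$ can be compared with the classical case. If $J$ is of type $A_2$, then $Z_J$ is the blow-up of $\mathbb P^2$ in its $\FF$-rational points. Proposition \ref{P.ample} gives the self-intersections $-1$ and $-q$ for its two kinds of boundary curves. These are the values for the components of the reduction of the two-dimensional Drinfeld space \cite{Mu79}.

\subsection{} Theorem \ref{T.alg} explains the vanishing theorem of Garland \cite{Ga} and Casselman \cite{Ca} geometrically. Since $M\setminus Z_\Gamma$ is affine and $M$ is smooth along $Z_\Gamma$, the intersection cohomology $IH^i(M,\mathbb Q_\ell)$ maps isomorphically to $H^i(Z_\Gamma,\mathbb Q_\ell)$ for $i<r$ and $\ell\ne p$. The former is pure of weight $i$, while the weight zero part of the latter is $H^i(\Delta,\mathbb Q_\ell)$. Hence $H^i(\Gamma,\mathbb Q)=0$ for $0<i<r$.

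\subsection{} Unlike $\Omega$, the space $Y$ is \textbf{not holomorphically convex}. The covering $Y\to X_C^{\mathrm{an}}$ is induced by $\cY\to\fM$, and $X$ contains the base locus of the pencil. So for each vertex $x$ of $\BT$, the space $Y$ contains the base change to $C$ of the projective variety $Z_x\cap\{f_1=0\}$. As $r\ge2$, these varieties are connected, and those of adjacent vertices meet. Their union is closed, connected and non-compact, and each holomorphic function on $Y$ is constant on it.

Over $\mathbb C$, a smooth projective variety with linear fundamental group has a holomorphically convex universal covering \cite{EKPR}. Since $\Gamma$ is linear, the corresponding statement for Berkovich spaces in characteristic $p$ is false.

\subsection{} There is also a counterpart of the van der Put transform of \cite{Ge}. Let $u$ be a meromorphic function on $\cY$ with divisor supported on $Z$, and let $P(u)(x)$ be its order along $Z_x$. For a facet $\sigma$ conjugate to $\sigma_{\{j\}}$, the stratum $Z_\sigma$ is a projective line, on which the divisor of $u$ has degree zero. By Proposition \ref{P.ample}, this is the harmonicity condition
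\[
\sum_xP(u)(x)+\sum_{i\ne j}d_{ij}\,P(u)(x_i)=0 .
\]
Here $x$ runs through the $q+1$ vertices that complete $\sigma$ to a chamber, and $x_i$ is the vertex of $\sigma$ of type $i$. We have not determined the image of $P$.

\subsection{} We have treated split groups only. We also do not know for which types other than $A$ the complex $\Gamma\backslash\BT$ is a skeleton of a smooth projective variety in characteristic zero.

\end{document}
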